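\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\la}{\lambda}
\newcommand{\e}{\varepsilon}
\newcommand{\n}{\mathsf n}
\newcommand{\Op}{\operatorname{Op}}

\begin{document}

\title[Curvature and the size of eigenfunctions]{Curvature and the size of individual eigenfunctions on compact manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the $L^4$-norms of eigenfunctions determine whether a compact surface is flat. The normalized fourth moment of real eigenfunctions is asymptotically at least $3/2$, and some sequence approaches this value if and only if the surface is flat. If the curvature is negative or positive, the fourth moment of every sequence is asymptotically at least the Gaussian value $3$. This is the lower half of the random wave prediction for that moment, and it classifies two-dimensional space forms by eigenfunctions instead of quasimodes. We also construct a uniformly bounded orthonormal eigenbasis on the round three-sphere. Thus the existence of such a basis does not force flatness, which answers one form of a question of Toth and Zelditch.
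\end{abstract}

\maketitle

\section{Introduction and main results}

How much of the curvature of a compact manifold is recorded in the Lebesgue norms of its eigenfunctions? Huang and Sogge \cite{HS} proved that the sign of a constant curvature can be recovered from the norms of log-quasimodes. We shall consider the question for exact eigenfunctions. For surfaces we shall see that flatness can be recovered from $L^4$-norms, with no assumption on the metric or on the geodesic flow. In higher dimensions we shall see that the best known candidate for a test of flatness, the existence of a uniformly bounded eigenbasis, fails.

Let us first review what is known. Throughout, $(M,g)$ is a smooth connected compact manifold of dimension $n\ge2$ without boundary. Norms are taken with respect to the Riemannian measure $dV$, normalized to have total mass one. An eigenfunction $e_\la$ has frequency $\la$ if $-\Delta_ge_\la=\la^2e_\la$, and $V_I$ denotes the span of the eigenfunctions with frequency in $I$. Sogge's estimates \cite{So} say that
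\[
\|\Phi\|_q\lesssim\la^{\mu(q)}\|\Phi\|_2,\quad \Phi\in V_{[\la,\la+1]},\quad
\mu(q)=\tfrac{n-1}2\bigl(\tfrac12-\tfrac1q\bigr),\quad 2<q\le\tfrac{2(n+1)}{n-1}.
\]
For the window $[\la,\la+(\log\la)^{-1}]$ on a space form, the sharp growth rates found in \cite{HS} are
\begin{equation}\label{HSrates}
\la^{\mu(q)},\qquad(\la/\log\la)^{\mu(q)},\qquad\la^{\mu(q)}(\log\la)^{-1/2}
\end{equation}
in positive, zero and negative curvature, respectively. See \cite{Bl,Zh} for later developments.

Growth rates of subcritical norms are not expected to separate the last two cases once quasimodes are replaced by eigenfunctions. On flat surfaces eigenfunctions are uniformly bounded in $L^4$, by Zygmund's theorem \cite{Zy}, and the conjectures in \cite{HS} predict the same in negative curvature. We shall instead ask how {\em small} an eigenfunction can be. Put
\[
\kappa(\Phi)=\|\Phi\|_4^4\big/\|\Phi\|_2^4.
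\]
A cosine has $\kappa=3/2$, and a Gaussian random variable has $\kappa=3$. Call a sequence of nonzero real functions $\Phi_k$ {\em admissible} if $\Phi_k\in V_{[\la_k,\la_k+\delta_k]}$ with $\la_k\to\infty$ and $\delta_k\to0$. This includes eigenfunctions and log-quasimodes. Our main result is the following.

\begin{theorem}\label{thm1}
Let $(M,g)$ be a compact surface with curvature $K$, and let $\Phi_k$ be admissible. Then
\begin{equation}\label{universal}
\liminf_{k\to\infty}\kappa(\Phi_k)\ge\tfrac32,
\end{equation}
and if equality holds then $K\equiv0$. Suppose, moreover, that the geodesic flow is Anosov, or that $K$ does not change sign and vanishes only on a set of measure zero. Then
\begin{equation}\label{gaussian}
\liminf_{k\to\infty}\kappa(\Phi_k)\ge3,
\end{equation}
and if $\kappa(\Phi_k)\to3$ then $\|\Phi_k\|_2^{-2}\Phi_k^2\,dV\to dV$ weakly.
\end{theorem}

In negative curvature Berry's random wave model \cite{Berry} predicts that $\kappa(e_\la)\to3$. This is known for dihedral Maass forms \cite{HK}, and for Hecke--Maass forms on the modular surface under the generalized Lindel\"of hypothesis \cite{BK}. We are not aware of an earlier proof of the lower bound on a general negatively curved surface. Note that \eqref{gaussian} has no exceptional subsequence and does not assume equidistribution. As we shall see in \S3, the constant $3$ is sharp for eigenfunctions on $S^2$ and for admissible sequences in negative curvature.

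Let $\kappa_-(M)$ be the lower limit of $\kappa(e_\la)$ as $\la\to\infty$, taken over all real eigenfunctions. Theorem~\ref{thm1} gives a characterization of flat metrics among all metrics on surfaces, as well as an eigenfunction version of the classification \eqref{HSrates}.

\begin{theorem}\label{thm2}
A compact surface is flat if and only if $\kappa_-(M)=3/2$. If the curvature $K$ is constant then, with $e_\la$ ranging over all real eigenfunctions,
\begin{align*}
K=0&\iff\kappa_-(M)<3,\\
K<0&\iff\kappa_-(M)\ge3\ \text{ and }\ \kappa(e_\la)=o(\la^{1/2}),\\
K>0&\iff\limsup_{\la\to\infty}\la^{-1/2}\kappa(e_\la)>0.
\end{align*}
\end{theorem}

A different test of flatness was proposed by Toth and Zelditch \cite{TZ}. Flat manifolds have orthonormal eigenbases that are uniformly bounded in $L^\infty$, and they asked whether uniformly bounded eigenfunctions characterize flatness. They obtained affirmative results for quantum completely integrable Laplacians. Whether the existence of one such basis forces flatness is recorded as open in \cite[Question 3.8]{EK}. Our other result says that it does not.

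\begin{theorem}\label{thm3}
There is an orthonormal basis $\{e_j\}$ of $L^2(S^3)$ consisting of real spherical harmonics such that $\sup_j\|e_j\|_\infty<\infty$. Consequently, for every $n\ge3$, the non-flat manifold $S^3\times\mathbb T^{n-3}$ has a uniformly bounded orthonormal eigenbasis.
\end{theorem}

Bourgain \cite{Bo1} found a uniformly bounded orthonormal basis for the holomorphic polynomials on $S^3\subset\mathbb C^2$; see \cite{Bo2,MO} for higher dimensions. These account for only $k+1$ of the $(k+1)^2$ dimensions of the $k$th eigenspace. Random bases of the full eigenspace have sup-norms of size $(\log k)^{1/2}$ \cite{BL}.

We should say plainly what is not proved here. The main conjectures of \cite{HS} concern upper bounds for polynomially thin windows in negative curvature. We fall short of these and do not improve the upper bounds in \eqref{HSrates}. Theorem~\ref{thm3} also does not decide whether $M$ must be flat when {\em all} of its normalized eigenfunctions are uniformly bounded.

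Let us describe the proofs and their sources. Zygmund's argument rests on the fact that a nonzero vector is a sum of two points of a given circle in at most one way. We use this microlocally, together with the div-curl lemma \cite{Mu}, to bound $\kappa$ from below in terms of the semiclassical measure. A deficit from the Gaussian value can only come from atoms in the fibers of that measure. We then show that the reciprocal of the mass of an atom solves the Jacobi equation, which is how curvature enters. This step uses classical arguments from projection theory and rectifiability \cite{Ma}. Those were applied to invariant measures of geodesic flows by Ledrappier and Lindenstrauss \cite{LL} and in \cite{HJJL}; see also \cite{Han}. For Theorem~\ref{thm3} we pair Bourgain's Rudin--Shapiro vectors with a local cosine basis in the sense of Coifman and Meyer \cite{CM}, and finish with a device of Olevskii \cite{Ol}.

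The paper is arranged as follows. We prove Theorem~\ref{thm1} in \S2, and we prove Theorem~\ref{thm2} and discuss sharpness in \S3. The basis on $S^3$ is constructed in \S4, which is independent of the preceding sections. Some open problems are collected in \S5.

\section{Proving the fourth moment estimates}

In this section $n=2$, and we rescale the metric to have area one. To prove Theorem~\ref{thm1} it suffices to consider admissible sequences for which $\kappa(\Phi_k)$ converges to a finite limit $\kappa_\infty$. We normalize in $L^2$, drop the index $k$, and set $h=1/\la$ and $r=(h^2\Delta_g+1)\Phi$. Then
\begin{equation}\label{setup}
\|\Phi\|_2=1,\quad\|\Phi\|_4=O(1),\quad\|r\|_2=o(h),\quad\|r\|_4=o(1).
\end{equation}
The last bound follows from the previous one by Sobolev embedding, since $r$ has frequencies at most $2/h$.

We use standard facts about semiclassical measures \cite[Chapter 5]{Zw}. Both $\Phi$ and $\Phi^2$ are bounded in $L^2$. After passing to a subsequence, there are therefore positive measures $\nu$ and $m$ on $T^*M$ with
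\[
\langle\Op_h(a)\Phi,\Phi\rangle\to\int a\,d\nu,\qquad
\langle\Op_h(a)\Phi^2,\Phi^2\rangle\to\int a\,dm,\qquad a\in C_0^\infty(T^*M),
\]
and $m(T^*M)\le\kappa_\infty$. By \eqref{setup}, $\nu$ is a probability measure on $S^*M$ that is invariant under the geodesic flow $G_s$. Since $\Phi$ is real, $\nu$ is also invariant under $\xi\mapsto-\xi$.

The functions $\Phi^2$ converge weakly in $L^2$ to some $\rho\ge0$ with $\int\rho\,dV=1$, and $\nu$ projects to $\rho\,dV$. So we can write $\nu=\int\nu_x\,dV(x)$, where $\nu_x$ is a measure of mass $\rho(x)$ on the circle $S_x^*M$. Let
\[
w(x,\xi)=\nu_x(\{\xi\}),\qquad Q(x)=\int w\,d\nu_x=\sum_\xi\nu_x(\{\xi\})^2.
\]
Atoms come in antipodal pairs of equal mass, and so
\begin{equation}\label{Qbound}
w\le\rho/2,\qquad Q\le\rho^2/2,\qquad\int w\,d\nu<\infty.
\end{equation}

We shall need two results. The first is analytic and the second geometric.

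\begin{proposition}\label{prop1}
We have
\begin{equation}\label{formula}
\kappa_\infty\ge3\int_M(\rho^2-Q)\,dV.
\end{equation}
\end{proposition}

\begin{proposition}\label{prop2}
For $\nu$-almost every $v\in S^*M$, with corresponding geodesic $\gamma_v$, one of the following holds.
\begin{enumerate}
\item[(a)] $w(G_sv)=0$ for almost every $s\in\R$.
\item[(b)] There is a positive solution $J$ on $\R$ of $J''+K(\gamma_v(s))J=0$ such that $w(G_sv)=1/J(s)$ for almost every $s\in\R$.
\end{enumerate}
\end{proposition}

Let us postpone their proofs and first see how they yield the theorem.

\begin{proof}[Proof of Theorem~\ref{thm1}]
By \eqref{formula} and \eqref{Qbound}, $\kappa_\infty\ge\frac32\int\rho^2\,dV\ge\frac32$, which is \eqref{universal}. If $\kappa_\infty=3/2$, then $\rho=1$ and $Q=1/2$ almost everywhere, and hence $w=1/2$ $\nu$-almost everywhere. By invariance and Fubini's theorem, (b) holds with $J\equiv2$ for almost every $v$. So $K$ vanishes at the base point of $\nu$-almost every $v$. Since $\nu$ projects to $dV$, we conclude that $K\equiv0$.

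To prove \eqref{gaussian}, let $W(v)=\int_0^1w(G_sv)\,ds$ and $R=\{W>0\}$. Up to a null set, $R$ is the invariant set on which (b) holds. By Poincar\'e recurrence, for almost every $v\in R$ the numbers $W(G_jv)$ do not tend to zero as $j\to+\infty$, nor as $j\to-\infty$. Thus
\begin{equation}\label{recur}
J(s)\ \text{does not tend to infinity as }s\to+\infty,\text{ nor as }s\to-\infty.
\end{equation}

If the flow is Anosov, then $|J|+|J'|\to\infty$ in at least one time direction. The function $U=J'/J$ solves $U'+U^2+K=0$ on all of $\R$, and so $|U|\le\max|K|^{1/2}$. Therefore $J$ itself tends to infinity in that direction. This contradicts \eqref{recur}, and so $\nu(R)=0$.

If $K\le0$, then $J$ is convex and hence constant by \eqref{recur}. If $K\ge0$, then $J$ is concave and positive, and so again constant. In both cases $K$ vanishes along $\gamma_v$. When $\{K=0\}$ has measure zero, this again gives $\nu(R)=0$.

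So, under either hypothesis, $\int Q\,dV=\int w\,d\nu=\int W\,d\nu=0$. Then \eqref{formula} becomes
\[
\kappa_\infty\ge3\int\rho^2\,dV=3+3\|\rho-1\|_2^2.
\]
This proves \eqref{gaussian}. If $\kappa(\Phi_k)\to3$, it also shows that every subsequence has a further subsequence with $\rho=1$, which is the last assertion.
\end{proof}

\noindent{\bf 2.1. Proof of Proposition~\ref{prop1}.}
Let
\[
\mathcal T=\{(x,\xi,\xi'):\xi,\xi'\in S_x^*M\},\qquad\mathcal T'=\mathcal T\setminus\{\xi'=-\xi\}.
\]
The map $(x,\xi,\xi')\mapsto(x,\xi+\xi')$ identifies unordered pairs in $\mathcal T'$ with the set $\{0<|\eta|_g\le2\}\subset T^*M$. Let $\tilde m$ be the measure on $\mathcal T'$, symmetric in $\xi$ and $\xi'$, whose image is the restriction of $m$ to this set. We shall show that
\begin{align}
\tilde m&=2\,(\nu_x\otimes\nu_x)\,dV\quad\text{on }\{\xi'\ne\pm\xi\},\label{off}\\
\tilde m(\{\xi'=\xi\})&\ge\int Q\,dV,\label{diag}\\
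m(\{\eta=0\})&\ge\int\rho^2\,dV.\label{zero}
\end{align}
The symmetry of $\nu_x$ gives $(\nu_x\otimes\nu_x)(\{\xi'=\pm\xi\})=2Q$. Adding the three contributions, we get
\[
\kappa_\infty\ge\int\bigl[2(\rho^2-2Q)+Q+\rho^2\bigr]\,dV,
\]
which is \eqref{formula}.

The bound \eqref{zero} is the easiest. If $\chi\in C_0^\infty(T^*M)$ is real and equals one near the zero section, then $\Op_h(\chi)\Phi^2\to\rho$ weakly in $L^2$. Hence $\int\chi^2\,dm\ge\int\rho^2\,dV$, and we let the support of $\chi$ shrink to the zero section.

For the other two statements we work in isothermal coordinates, in which $g=e^{2u}|dx|^2$ and
\begin{equation}\label{helm}
h^2\Delta\Phi+e^{2u}\Phi=e^{2u}r,
\end{equation}
with $\Delta$ the Euclidean Laplacian. All symbols will have $x$-support in a relatively compact open subset $\Omega$ of the chart. We multiply $\Phi$ by a cutoff that equals one near $\overline\Omega$, which only introduces $O(h^\infty)$ errors.

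For $a\in C_0^\infty(\Omega\times\R^2)$, let $\Phi_a=a(x,hD)\Phi$. These functions are bounded in $L^4$, and $\Phi_a\overline{\Phi_b}\to\int a\bar b\,d\nu_x$ weakly in $L^2$. For $\sigma\in C_0^\infty(\Omega\times\R^2\times\R^2)$, write $\sigma(x,\xi,\xi')=\iint\check\sigma(x,y,y')e^{i(y\cdot\xi+y'\cdot\xi')}\,dy\,dy'$, and set
\[
B_\sigma(x)=\iint\check\sigma(x,y,y')\,\Phi(x+hy)\,\Phi(x+hy')\,dy\,dy'.
\]
Since $\check\sigma$ is rapidly decreasing, $B_\sigma$ is bounded in $L^2$. Note that $B_\sigma=\Phi_a\Phi_b$ if $\sigma=a(x,\xi)b(x,\xi')$. Also $B_\sigma=B_{\sigma^s}$, where $\sigma^s$ is the symmetrization of $\sigma$ in $\xi,\xi'$.

\begin{lemma}\label{calculus}
If the restrictions of $\sigma_1$ and $\sigma_2$ to $\mathcal T$ have compact support in $\mathcal T'$, then
\[
\int B_{\sigma_1}\overline{B_{\sigma_2}}\,dV\to\int\sigma_1^s\,\overline{\sigma_2^s}\,d\tilde m.
\]
\end{lemma}

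\begin{proof}
Suppose first that $\sigma=(|\xi|^2-e^{2u(x)})\sigma_0$, with $\sigma_0\in C_0^\infty$. Then $\check\sigma=-(\Delta_y+e^{2u(x)})\check\sigma_0$. We integrate by parts in $y$ and use \eqref{helm}, together with $e^{2u(x+hy)}-e^{2u(x)}=O(h|y|)$. This gives
\[
\|B_\sigma\|_2\lesssim\bigl(h\|\Phi\|_4+\|r\|_4\bigr)\|\Phi\|_4+O(h^\infty)=o(1).
\]
The same holds with $\xi'$ in place of $\xi$. Every symbol vanishing on $\mathcal T$ is a sum of two symbols of these forms. So, up to $o(1)$ in $L^2$, $B_\sigma$ depends only on the restriction of $\sigma^s$ to $\mathcal T$.

Next, let $\beta\in C_0^\infty(\R^2)$ equal one on a large ball. Spectral localization gives $\beta(hD)\Phi=\Phi+O_{L^4}(h^\infty)$. If $\chi\in C_0^\infty(\Omega\times\R^2)$ and $\sigma=\chi(x,\xi+\xi')\beta(\xi)\beta(\xi')$, then
\[
B_\sigma=\chi(x,hD)\bigl[(\beta(hD)\Phi)^2\bigr]=\chi(x,hD)\Phi^2+o_{L^2}(1).
\]
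Taking $\chi$ supported in $\{|\eta|_g>2\}$, we see that $m$ vanishes there.

Finally, identify $\R^2$ with $\mathbb C$ and parametrize $\mathcal T'$ by $\xi=e^{u+i(\theta+t)}$ and $\xi'=e^{u+i(\theta-t)}$, with $|t|<\pi/2$. Then $\xi+\xi'=2e^{u+i\theta}\cos t$. The function $\sigma_j^s$ is even in $t$, and a smooth even function of $t$ is a smooth function of $t^2$, smoothly in any parameters \cite{Wh}. Hence $\sigma_j^s=\chi_j(x,\xi+\xi')$ on $\mathcal T$, for some $\chi_j\in C_0^\infty$ vanishing near $\eta=0$. It follows that $B_{\sigma_j}=\chi_j(x,hD)\Phi^2+o_{L^2}(1)$, and the lemma follows from the definition of $m$.
\end{proof}

Let us now prove \eqref{off}. Fix a point of $\mathcal T$ with $\xi'\ne\pm\xi$. Let $a$ and $b$ be real symbols supported so close to $(x,\xi)$ and $(x,\xi')$, respectively, that $\xi\wedge\xi'=\xi_1\xi_2'-\xi_2\xi_1'$ has a fixed nonzero sign on the product of their supports. Consider the current
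\[
X_a=\operatorname{Re}\bigl(\overline{\Phi_a}\,hD\Phi_a\bigr).
\]
Since $hD_i\Phi_a=\Phi_{\xi_ia}+O_{L^4}(h)$, it is bounded in $L^2$ and converges weakly to $\int a^2\xi\,d\nu_x$. Commuting $a(x,hD)$ through \eqref{helm} gives $(h^2\Delta+e^{2u})\Phi_a=O_{L^2}(h)$. Therefore
\[
\operatorname{div}X_a=h^{-1}\operatorname{Im}\bigl(\overline{\Phi_a}\,(h^2\Delta+e^{2u})\Phi_a\bigr)
\]
is bounded in $L^{4/3}$, and hence precompact in $H^{-1}$. The same is true of $X_b$.

The div-curl lemma \cite{Mu} says that if two planar vector fields converge weakly in $L^2$, and their divergences are precompact in $H^{-1}_{\rm loc}$, then their wedge product converges in the sense of distributions to the wedge product of the limits. Thus
\begin{equation}\label{divcurl}
\int X_a\wedge X_b\,dV\to\int\!\!\iint a^2(x,\xi)\,b^2(x,\xi')\,(\xi\wedge\xi')\,d\nu_x(\xi)\,d\nu_x(\xi')\,dV.
\end{equation}

We can also compute this limit with Lemma~\ref{calculus}. Up to $O(h)$ in $L^1$,
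\[
X_a^iX_b^j=\tfrac12\operatorname{Re}\Bigl[(\Phi_{\xi_ia}\Phi_{\xi_jb})\,\overline{(\Phi_a\Phi_b)}+(\Phi_{\xi_ia}\Phi_b)\,\overline{(\Phi_a\Phi_{\xi_jb})}\Bigr].
\]
Because $a$ and $b$ have disjoint supports, the integral of each term in the brackets tends to $\frac12\int a^2(x,\xi)b^2(x,\xi')\,\xi_i\xi_j'\,d\tilde m$. So the limit in \eqref{divcurl} also equals
\[
\tfrac12\int a^2(x,\xi)\,b^2(x,\xi')\,(\xi\wedge\xi')\,d\tilde m.
\]
By polarization and the Stone--Weierstrass theorem, the functions $a^2(x,\xi)b^2(x,\xi')$ determine a measure near our point. Since $\xi\wedge\xi'\ne0$ there, we obtain \eqref{off}.

To prove \eqref{diag}, let $a$ be real with small support. By Lemma~\ref{calculus} and the weak lower semicontinuity of the $L^2$-norm,
\[
\int a^2(x,\xi)\,a^2(x,\xi')\,d\tilde m=\lim\int|\Phi_a|^4\,dV\ge\int\Bigl(\int a^2\,d\nu_x\Bigr)^2dV.
\]
Monotone convergence then gives $\tilde m(\{\xi,\xi'\in O\})\ge\int\nu_x(O)^2\,dV$ for every small open set $O\subset S^*M$. Now take finitely many disjoint open sets of diameter at most $\e$ whose union has full $\nu$-measure. Summing over them yields
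\[
\tilde m(\{\operatorname{dist}(\xi,\xi')\le\e\})\ge\int Q\,dV.
\]
Letting $\e\to0$ gives \eqref{diag} and completes the proof of Proposition~\ref{prop1}.\qed

\medskip
\noindent{\bf 2.2. Proof of Proposition~\ref{prop2}.}
We shall use only that $\nu$ is invariant and that $\rho\in L^2$.

It suffices to show that every point of $S^*M$ lies in an open flow box in which (a) or (b) holds on almost every orbit segment. Indeed, finitely many such boxes cover $S^*M$, and the orbits that meet one of their exceptional sets form a null set. Any other orbit is covered by overlapping open intervals, on each of which (a) or (b) holds. The two alternatives are incompatible on an overlap, and two solutions $J$ must agree there.

Fix $v_0\in S^*M$. Choose coordinates $(t,y)$, centered at its base point, in which $\gamma_{v_0}$ starts in the direction of the $t$-axis. The nearby geodesics are graphs $y=Y(t,\alpha)$, $|t|\le\tau$, of solutions of a smooth second order equation. Here $\alpha=(\alpha_1,\alpha_2)=(y(0),y'(0))$ ranges over a small disc $\mathcal B$. We use $(\alpha,t)$ as coordinates on $S^*M$ near $v_0$. By invariance, in these coordinates $\nu=d\n(\alpha)\,ds$, where $s$ is arc length and $\n$ is a finite measure on $\mathcal B$.

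For $\alpha,\alpha'\in\mathcal B$, put $z=\alpha'-\alpha$ and $F(t)=Y(t,\alpha')-Y(t,\alpha)$. Then
\[
F(0)=z_1,\qquad F'(0)=z_2,\qquad|F''|\le C|z|,
\]
with $C$ independent of small $\tau$. Fix $\tau\le1$ so that $C\tau$ is small, and allow constants to depend on $\tau$ from now on. Define the cone
\[
\mathcal C(\alpha)=\{\alpha'\in\mathcal B\setminus\{\alpha\}:|z_1|\le\tfrac\tau2|z_2|\}.
\]
If $\alpha'\in\mathcal C(\alpha)$, then $|F'-z_2|\le|z_2|/4$ and $F$ has a zero with $|t|\le2\tau/3$. Consequently
\begin{equation}\label{incone}
|\{|t|\le\tau:|F(t)|\le\e\}|\lesssim\e/|z|,\qquad\alpha'\in\mathcal C(\alpha),
\end{equation}
and the reverse inequality holds once $\e$ is small enough, depending on $z$. If $\alpha'\notin\mathcal C(\alpha)$, Taylor's formula gives
\begin{equation}\label{outcone}
|F(t)|\gtrsim|z|,\qquad|t|\le\tau/4.
\end{equation}
Our flow box will be $\{\alpha\in\mathcal B,\ |t|<\tau/4\}$.

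For a disc $B\subset\mathcal B$, let $\rho_B(t,y)$ be the density of the image of $\n|_B\times dt$ under $(\alpha,t)\mapsto(t,Y(t,\alpha))$. It is comparable to the $\nu_x$-mass of the covectors over $x=(t,y)$ whose parameter lies in $B$. In particular $\rho_B\in L^2$, and $w\lesssim\rho_B$ at almost every $(\alpha,t)$ with $\alpha\in B$.

\smallskip
{\em Step 1. The conical energy is finite.} By the lower bound corresponding to \eqref{incone}, Fatou's lemma and Young's inequality,
\begin{align*}
\iint_{\alpha'\in\mathcal C(\alpha)}\frac{d\n(\alpha')\,d\n(\alpha)}{|z|}
&\lesssim\liminf_{\e\to0}\frac1\e\iiint_{|y-y'|\le\e}\rho_{\mathcal B}(t,y)\,\rho_{\mathcal B}(t,y')\,dy\,dy'\,dt\\
&\lesssim\|\rho_{\mathcal B}\|_2^2.
\end{align*}
So, for $\n$-almost every $\alpha$,
\begin{equation}\label{energy}
\mathcal E(\alpha,\delta)=\int_{\alpha'\in\mathcal C(\alpha),\,|z|\le\delta}\frac{d\n(\alpha')}{|z|}\to0\quad\text{as }\delta\to0.
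\end{equation}

\smallskip
{\em Step 2. Atoms force positive lower density.} Let $B$ range over the discs in $\mathcal B$ with rational center and radius. By Lebesgue's differentiation theorem, for $\n\times dt$-almost every $(\alpha,t)$ and every such $B\ni\alpha$,
\[
w(\alpha,t)\lesssim\rho_B(t,Y(t,\alpha))=\lim_{\e\to0}\frac1{2\e}\,\n(\{\alpha'\in B:|F(t)|\le\e\}).
\]
Take $B$ of diameter at most $\delta$, integrate over $|t|<\tau/4$, and use Fatou's lemma. By \eqref{outcone}, the points $\alpha'\notin\mathcal C(\alpha)$ contribute only if $|z|\lesssim\e$. The contribution of the remaining points is controlled by \eqref{incone}. Thus
\[
\int_{|t|<\tau/4}w(\alpha,t)\,dt\lesssim\Theta_*(\alpha)+\mathcal E(\alpha,\delta),\qquad
\Theta_*(\alpha)=\liminf_{\e\to0}\frac{\n(B(\alpha,\e))}\e.
\]
Let $E$ be the set of $\alpha$ for which \eqref{energy} holds and $\Theta_*(\alpha)>0$. Letting $\delta\to0$, we conclude that (a) holds in the box for almost every $\alpha\notin E$.

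\smallskip
{\em Step 3. The set $E$ is rectifiable.} Let $c=\tau/10$. For positive integers $k$ and $l$, let $E_{k,l}$ be the set of $\alpha$ such that
\[
\n(B(\alpha,\e))\ge\e/k\ \text{ for all }\e\le1/l,\qquad\mathcal E(\alpha,1/l)<c/(2k).
\]
These sets cover $E$. Suppose that $\alpha,\alpha'\in E_{k,l}$ satisfy $0<|z|\le1/(2l)$ and $|z_1|\le\frac\tau4|z_2|$. Then $B(\alpha',c|z|)\cap\mathcal B$ lies in $\mathcal C(\alpha)$, within distance $2|z|$ of $\alpha$. It therefore contributes at least $c/(2k)$ to $\mathcal E(\alpha,1/l)$, which is impossible. Hence $|z_2|\le\frac4\tau|z_1|$ on every subset of $E_{k,l}$ of diameter at most $1/(2l)$. It follows that $E$ is a countable disjoint union of Borel subsets $\Gamma$ of Lipschitz graphs $\alpha_2=\psi(\alpha_1)$.

\smallskip
{\em Step 4. The Jacobi equation.} Parametrize such a set $\Gamma$ by $\sigma=\alpha_1$. If a subset of $\Gamma$ is null for $d\sigma$, then its image under each Lipschitz map $Y(t,\cdot)$ is null. The subset is then $\n$-null, because $\nu$ has an absolutely continuous projection. So $\n|_\Gamma=\theta(\sigma)\,d\sigma$, with $0<\theta<\infty$ at $\n$-almost every point.

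Let $\gamma_\sigma(s)$ be the unit speed geodesic with parameter $(\sigma,\psi(\sigma))$, with $s=0$ corresponding to $t=0$. The map $(\sigma,s)\mapsto\gamma_\sigma(s)$ is Lipschitz. Its Jacobian is $|j_\sigma(s)|$, where $j_\sigma$ is the normal component of $\partial_\sigma\gamma_\sigma$. For almost every $\sigma$, this function solves $j''+Kj=0$. It is not identically zero, since $\partial_\sigma\gamma_\sigma(0)=\partial_y$ is transverse to the geodesic. So its zeros are isolated and simple.

By the area formula, for every Borel function $f\ge0$ supported in the part of the box where $\alpha\in\Gamma$,
\[
\int f\,d\nu=\iint f(\sigma,s)\,\theta(\sigma)\,d\sigma\,ds
=\int_M\ \sum_{\gamma_\sigma(s)=x}f(\sigma,s)\,\frac{\theta(\sigma)}{|j_\sigma(s)|}\ dV(x).
\]
Distinct pairs $(\sigma,s)$ are distinct points of $S^*M$. So the uniqueness of disintegration shows that $w=\theta/|j_\sigma|$ almost everywhere on this part of the box. Since $\int w\,d\nu<\infty$ by \eqref{Qbound}, $1/|j_\sigma|$ is integrable along almost every segment. It follows that $j_\sigma$ has no zeros on the open segment. Thus (b) holds in the box, with $J=|j_\sigma|/\theta(\sigma)$. This completes the proof of Proposition~\ref{prop2}.\qed

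\section{Characterizing flat surfaces and space forms using eigenfunctions}

\begin{proof}[Proof of Theorem~\ref{thm2}]
If $\kappa_-(M)=3/2$, then $M$ is flat by Theorem~\ref{thm1}. Conversely, a compact flat surface is a torus or a Klein bottle. On a torus we can use the eigenfunctions $\cos(2\pi k\,\xi\cdot x)$, $k\in\mathbb N$, where $\xi\ne0$ belongs to the dual lattice. A flat Klein bottle is the quotient of $\R^2$ by the group generated by $(x,y)\mapsto(x+a,-y)$ and $(x,y)\mapsto(x,y+b)$, and there we can use $\cos(2\pi kx/a)$. All of these functions have $\kappa=3/2$, and so $\kappa_-(M)=3/2$ by \eqref{universal}.

Now suppose that $K$ is constant. If $K\ne0$, then $\kappa_-(M)\ge3$ by \eqref{gaussian}. This proves the first equivalence. If $K\le0$, the bounds of \cite[Theorem 1.1]{HS} with $q=4$ give $\kappa(e_\la)=o(\la^{1/2})$. If $K>0$, then $M$ is a round sphere or projective plane. The eigenfunctions $\operatorname{Re}(x_1+ix_2)^{2k}$ are defined on both, and they have $\kappa\approx k^{1/2}$. The other two equivalences follow.
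\end{proof}

Let us also see that $3$ is the correct threshold. On a flat torus, consider a nonconstant real eigenfunction $\sum c_\xi e^{2\pi i\xi\cdot x}$ with $\sum|c_\xi|^2=1$. Zygmund's computation gives
\[
\kappa=3-3\sum|c_\xi|^4,
\]
which is the case of equality in \eqref{formula} for a purely atomic $\nu_x$. So on flat surfaces {\em every} real eigenfunction has $\kappa<3$.

Next, let $V$ be a space of real functions with orthonormal basis $e_1,\dots,e_N$, and put $D(x)=\sum e_j(x)^2$. The average of $\kappa$ over the unit sphere of $V$ equals
\[
\frac3{N(N+2)}\int D^2\,dV.
\]
For the eigenspaces of $S^2$ we have $D\equiv N$, and hence $\kappa_-(S^2)=3$. If $K<0$, $\delta\to0$ and $\delta\log\la\to\infty$, then B\'erard's local Weyl law \cite{Be} gives $D=(1+o(1))N$ uniformly for $V=V_{[\la,\la+\delta]}$. So every negatively curved surface has an admissible sequence with $\kappa\to3$.

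\section{A uniformly bounded eigenbasis on the three-sphere}

We now prove Theorem~\ref{thm3}. The assertion about $S^3\times\mathbb T^{n-3}$ follows from the one about $S^3$ by taking products with sines and cosines.

Identify $S^3$ with $SU(2)$. Fix $k$, which we may assume to be large, and put $N=k+1$. All constants will be independent of $k$. Let $\pi$ be the natural irreducible unitary representation on the space $V$ of homogeneous polynomials of degree $k$ in $(z_0,z_1)$, with orthonormal basis
\[
e_j=\binom kj^{1/2}z_0^{k-j}z_1^j,\qquad0\le j\le k.
\]
The complex eigenspace with eigenvalue $k(k+2)$ has dimension $N^2$ and is spanned by the functions
\[
f_{u,v}(g)=N^{1/2}\langle\pi(g)u,v\rangle,\qquad u,v\in V.
\]
By Schur's orthogonality relations, $\langle f_{u,v},f_{u',v'}\rangle=\langle u,u'\rangle\overline{\langle v,v'\rangle}$.

We shall measure vectors with the two $\pi$-invariant norms
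\[
\|u\|_{(\infty)}=\sup_g|\langle u,\pi(g)e_0\rangle|,\qquad
\|v\|_{(1)}=N\int|\langle v,\pi(g)e_0\rangle|\,dg.
\]
Schur's relations also give $\langle u,v\rangle=N\int\langle u,\pi(g)e_0\rangle\langle\pi(g)e_0,v\rangle\,dg$, and hence
\begin{equation}\label{pairing}
\|f_{u,v}\|_\infty\le N^{1/2}\,\|u\|_{(\infty)}\,\|v\|_{(1)}.
\end{equation}
Up to a unimodular factor,
\[
\pi(g)e_0=\sum_j\beta_p(j)e^{ij\varphi}e_j,\qquad
\beta_p(j)=\Bigl[\binom kjp^j(1-p)^{k-j}\Bigr]^{1/2},
\]
and Haar measure makes $p$ uniformly distributed on $[0,1]$.

In view of \eqref{pairing}, we want one orthonormal system that is as spread out as possible and another that is as localized as possible. The first is essentially that of Bourgain \cite{Bo1}, and we include the short proof.

\begin{lemma}\label{flat}
The space $V_-=\operatorname{span}\{e_j:j<k/2\}$ has an orthonormal basis $\{u_a\}$ with $\|u_a\|_{(\infty)}\lesssim N^{-1/2}$.
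\end{lemma}

\begin{proof}
The Rudin--Shapiro signs $\sigma_j=\pm1$ satisfy $|\sum_{j\in I}\sigma_je^{ij\varphi}|\lesssim|I|^{1/2}$ for every $\varphi$ and every interval $I$ of nonnegative integers \cite{Ru}. Let $D=\dim V_-\approx N$, and set
\[
u_a=D^{-1/2}\sum_{j<D}\sigma_je^{2\pi iaj/D}e_j,\qquad0\le a<D.
\]
These vectors are orthonormal. The sequence $\beta_p$ is log-concave, and so its superlevel sets are intervals. Therefore
\[
|\langle u_a,\pi(g)e_0\rangle|\lesssim D^{-1/2}\int_0^\infty\bigl(\#\{j:\beta_p(j)>s\}\bigr)^{1/2}\,ds.
\]
Let $b=\max_j\beta_p(j)$ and $\ell=\#\{j:\beta_p(j)>b/2\}$. Since $\sum_j\beta_p(j)^2=1$, we have $\ell b^2\le4$. Log-concavity gives $\#\{j:\beta_p(j)>2^{-r}b\}\le2r\ell$ for integers $r\ge1$. So the integral is $O\bigl(b\sum_r2^{-r}(r\ell)^{1/2}\bigr)=O(1)$.
\end{proof}

\begin{lemma}\label{localized}
The space $V$ has an orthonormal basis $\{v_b\}$ with $\|v_b\|_{(1)}\lesssim1$.
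\end{lemma}

\begin{proof}
We first give a criterion for $\|v\|_{(1)}$ to be bounded. The function $p\mapsto N\beta_p(r)^2$ is a beta probability density. Let $\bar p$ be its mean and $\varsigma^2\le(r+1)/N^2$ its variance. The Schwarz inequality with weight $1+(p-\bar p)^2/\varsigma^2$ gives
\[
\|e_r\|_{(1)}=N\int_0^1\beta_p(r)\,dp\lesssim(N\varsigma)^{1/2}\le(r+1)^{1/4}.
\]
For $p\in[0,1]$, $q=\sqrt{p(1-p)}$ and $\omega\in\R$, let
\[
\mathcal N_{p,\omega}=(1-p)z_1\partial_1+pz_0\partial_0-q\bigl(e^{i\omega}z_1\partial_0+e^{-i\omega}z_0\partial_1\bigr).
\]
The coefficient matrix of this operator is a rank one orthogonal projection. So $\mathcal N_{p,\omega}=\pi(g)\,z_1\partial_1\,\pi(g)^{-1}$ for some $g$, and it has eigenvectors $\pi(g)e_r$ with eigenvalues $r$. We expand $v$ in these and use $\sum(r+1)^{-3/2}<\infty$ to get
\begin{equation}\label{criterion}
\|v\|_{(1)}\lesssim\|v\|+\|\mathcal N_{p,\omega}v\|.
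\end{equation}

We now construct the basis. Let $I$ be the largest integer with $(I+1)^2\le N/2$, and list the numbers $i^2$ and $N-i^2$, $0\le i\le I$, as $0=a_0<a_1<\dots<a_{2I+1}=N$. They cut $\{0,\dots,k\}$ into blocks $[a_i,a_{i+1})$. The lengths $L_i=a_{i+1}-a_i$ of adjacent blocks are comparable, and
\[
L_i^2\approx1+m_i,\qquad m_i=\min(a_i,k-a_i).
\]

Fix a smooth function $\vartheta:\R\to[0,\pi/2]$ with $\vartheta(t)=0$ for $t\le-1$ and $\vartheta(t)+\vartheta(-t)=\pi/2$. Put $\e_i=\frac12\min(L_{i-1},L_i)$ and
\[
b_i(j)=\sin\vartheta\Bigl(\frac{j+\frac12-a_i}{\e_i}\Bigr)\,\cos\vartheta\Bigl(\frac{j+\frac12-a_{i+1}}{\e_{i+1}}\Bigr),\qquad0\le j\le k.
\]
The first factor is omitted for the first block, and the second for the last block. Following \cite{CM}, we set
\[
v_{i,l}=\sqrt{\frac2{L_i}}\ \sum_jb_i(j)\cos\Bigl(\frac{\pi(l+\frac12)(j+\frac12-a_i)}{L_i}\Bigr)e_j,\qquad0\le l<L_i.
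\]
These vectors form an orthonormal basis of $V$. Indeed, they would if $b_i$ were the indicator function of the $i$th block, by the orthogonality of the discrete cosine transform. The cosines are even about $a_i-\frac12$ and odd about $a_{i+1}-\frac12$. So passing from the indicators to the $b_i$ amounts to applying a plane rotation to each of the disjoint pairs of coordinates $j=a_i-\frac12\pm t$, $0<t<\e_i$.

It remains to bound $\|v_{i,l}\|_{(1)}$. Let $C_0$ be a large constant. If $m_i\le C_0$, then $v_{i,l}$ involves only $O(1)$ of the first or of the last $e_j$, and we apply \eqref{criterion} with $p=0$ or $p=1$.

Suppose then that $m=m_i>C_0$, and write $L=L_i$ and $b=b_i$. The vector $v_{i,l}$ is a combination, with bounded coefficients, of two vectors of the form
\[
v=L^{-1/2}\sum_jb(j)e^{i\omega j}e_j.
\]
Here $b$ is supported in $|j-a_i|\le2L$, $|b|\le1$, and its second difference is $O(L^{-2})$. We take $p=a_i/k$ and claim that $\|\mathcal N_{p,\omega}v\|\lesssim1$.

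With $s_j=\sqrt{(j+1)(k-j)}$ and $d_j=(1-p)j+p(k-j)$, the coefficient of $L^{-1/2}e^{i\omega j}e_j$ in $\mathcal N_{p,\omega}v$ is
\begin{equation}\label{coefficient}
d_jb(j)-qs_{j-1}b(j-1)-qs_jb(j+1).
\end{equation}
It vanishes unless $|j-a_i|\le2L+1$. For these $j$, put $t_j=\sqrt{j(k-j)}$. Since $L^2\approx m$ is large,
\[
q\approx(m/k)^{1/2},\qquad t_j\approx(mk)^{1/2},\qquad qt_j\approx L^2.
\]
Also $s_j^2-t_j^2=k-j$ and $s_{j-1}^2-t_j^2=j$, and so $q|s_j-t_j|+q|s_{j-1}-t_j|\lesssim1$. Thus \eqref{coefficient} equals
\[
(d_j-2qt_j)\,b(j)-qt_j\bigl(b(j+1)-2b(j)+b(j-1)\bigr)+O(1).
\]
The second term is $O(1)$. So is the first, since
\[
d_j-2qt_j=\bigl(\sqrt{(1-p)j}-\sqrt{p(k-j)}\bigr)^2=\frac{(j-a_i)^2}{d_j+2qt_j}\lesssim1.
\]
There are $O(L)$ nonzero coefficients, and the claim follows. By \eqref{criterion}, this proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm3}]
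By \eqref{pairing} and the two lemmas, the functions $f_{u_a,v_b}$ are orthonormal and uniformly bounded.

The antiunitary map $\mathcal J\sum c_je_j=\sum(-1)^j\bar c_je_{k-j}$ commutes with $\pi$, and so $\overline{f_{u,v}}=f_{\mathcal Ju,\mathcal Jv}$. Since $\mathcal JV_-$ is orthogonal to $V_-$, the functions
\begin{equation}\label{realbasis}
\sqrt2\operatorname{Re}f_{u_a,v_b},\qquad\sqrt2\operatorname{Im}f_{u_a,v_b}
\end{equation}
are real, orthonormal and uniformly bounded. If $k$ is odd there are $N^2$ of them, and we are done.

If $k$ is even there are $N^2-N$ of them. Their orthogonal complement in the eigenspace is $\{f_{e_{k/2},v}:v\in V\}$, which is closed under conjugation. Let $y_1,\dots,y_N$ be a real orthonormal basis of this complement. Each $y_i$ is bounded by $N^{1/2}$.

We absorb the $y_i$ as in \cite{Ol}. Choose $L=2^s$ with $N/2<L\le N$. To each $y_i$ assign $L-1$ of the functions \eqref{realbasis}, using none of them twice. The $L\times L$ orthogonal Haar matrix has one column with all entries equal to $L^{-1/2}$. In each row, the other nonzero entries have absolute values $2^{-1/2},2^{-1},\dots,2^{-s/2}$, each occurring once. Apply this matrix to each group of $L$ functions, with $y_i$ corresponding to the constant column. We obtain $L$ real orthonormal functions with the same span, bounded by
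\[
(N/L)^{1/2}+C\sum_{r\ge1}2^{-r/2}\lesssim1.
\]
Together with the unused functions in \eqref{realbasis}, they form the required basis of the eigenspace.
\end{proof}

\section{Some other problems related to the size of eigenfunctions}

The reverse of \eqref{gaussian} for eigenfunctions in negative curvature remains open. By Theorem~\ref{thm1} it would imply equidistribution on $M$. Even the boundedness of $\kappa(e_\la)$ would be a power improvement of the $L^4$ estimate in \cite{HS}.

Since $\kappa(e_\la)\le\|e_\la\|_\infty^2/\|e_\la\|_2^2$, Theorem~\ref{thm1} shows that real $L^2$-normalized eigenfunctions on negatively or positively curved surfaces satisfy $\liminf\|e_\la\|_\infty\ge\sqrt3$. Must the sup-norms tend to infinity? Our argument reaches only the fourth moment. For higher moments, a given vector is a sum of points of the circle in infinitely many ways, and we have no substitute for Lemma~\ref{calculus}. The same difficulty arises for the fourth moment when $n\ge3$.

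Finally, the proof of Theorem~\ref{thm3} uses the tensor product structure of the eigenspaces of $S^3$. It would be interesting to know which other spheres have uniformly bounded eigenbases, and whether any non-flat surface has one.

\end{document}
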